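# Bohr–Sommerfeld Quantization of Reflected and Creeping Periodic Orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a spectral determinant built from Bohr–Sommerfeld quantized periodic orbits and creeping orbits locates the individual high-energy resonances of the $n$-disk scattering system. This holds for every configuration without eclipse, whatever the dimension $2\delta$ of its repeller. Near the real axis, zeros and resonances agree with multiplicity to within $\exp(-|k|^\gamma)$, for any $\gamma<1-\delta$. The proof rests on a factorial bound for the $\hbar$ corrections that is uniform over all orbits and all transverse quantum numbers.

---

Resonances of the three-disk system are commonly computed as zeros of the Gutzwiller–Voros determinant [1,2]. Vattay [3] read this determinant as a product of Bohr–Sommerfeld (BS) conditions, one for each periodic orbit and transverse quantum number. He found numerically that it improves when the action is not linearized. Exact $\hbar$ corrections [4] and creeping orbits [5] have also been included. Wirzba [6] extracted both kinds of orbit from each fixed order of the exact cumulant expansion, and stressed that the limits of high order and high energy do not commute. Error estimates for individual resonances are known for two obstacles, which trap a single orbit [7]. For a chaotic repeller there are bounds on the number of resonances [8], but, as noted there, the periodic orbit method lacks a rigorous justification. The long-time trace formulae of [9] concern closed systems without boundary.

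In this letter we construct a BS determinant, Eq. (13), and prove that its zeros give all high-energy resonances near the real axis. The difficulty is that the exact determinant can only be bounded below by about $\exp(-k^\delta)$. It must therefore be approximated beyond all orders in $\hbar\sim1/k$, using orbits much longer than the Ehrenfest time. For $\delta\ge1/3$, even creeping waves, of size $\exp(-ck^{1/3})$, exceed the permitted error.

We consider finitely many disjoint closed disks in the plane, with Dirichlet conditions. We assume that there is no eclipse: no disk meets the convex hull of two others. Let $2\delta$ be the box dimension of the trapped set of the billiard map. For two disks $\delta=0$. For more disks this set is a horseshoe, and $\delta<1$ [10]. Fix
$$\delta<\alpha<\beta<1,\qquad 0<\gamma<\alpha-\delta .$$
Choose $0<\varepsilon<1/10$ with $\delta+\gamma+5\varepsilon<\alpha$ and $\alpha+\varepsilon<\beta$, and put $\eta=\varepsilon/2$. Throughout, $K$ is large and
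$$|k-K|\le20K^\eta,\qquad N=\lfloor K^\alpha\rfloor,\qquad M=\lfloor K^\beta\rfloor. \tag{1}$$
The constants $c,C>0$ never depend on $k$, $K$ or the orbit. The letter $X$ denotes a bound of the form $\exp(CK^\eta)$. We call a quantity *negligible* if it is $O(e^{-cM})$. It stays negligible after multiplication by $X^N$.

We begin by describing orbits through their directions. Write $\omega=(\cos\theta,\sin\theta)$ and $\omega^\perp=d\omega/d\theta$. A *flight* $e$ is an ordered pair of distinct disks. The directions of vectors from the first disk to the second form an arc $I_e$ of length less than $\pi$.

Consecutive flights have disjoint arcs. Otherwise the middle disk would contain points $x,x'$ with $x-s\omega$ in the first disk and $x'+s'\omega$ in the last, for some $s,s'>0$. The segment joining these two outer points would meet $[x,x']$, which is an eclipse. We enlarge each $I_e$ slightly to a closed arc $J_e$, keeping both properties.

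Consider a bounce from direction $\theta'$ to direction $\theta$ at a disk with centre $x_0$ and radius $a$. The angle $\psi=\theta-\theta'$ stays in a compact subset of $(0,2\pi)$. Put $\psi^+=\psi$ and $\psi^-=2\pi-\psi$. The ray can reflect, or creep around either side of the disk. The corresponding actions are
$$\phi^0=(\omega'-\omega)\cdot x_0-2a\sin(\psi/2),\qquad \phi^\pm=(\omega'-\omega)\cdot x_0+a\psi^\pm. \tag{2}$$
A reflection takes place at $x_0+a(\omega-\omega')/|\omega-\omega'|$. A creeping ray arrives at $x_0\mp a\omega'^\perp$ and leaves from $x_0\mp a\omega^\perp$.

A *word* $w$ of length $|w|=n$ is a closed sequence of $n$ flights, with a marked start and with each bounce labelled $0$, $+$ or $-$. There are at most $C^n$ such words. Let $\Phi(\theta_0,\dots,\theta_{n-1})$ be the sum of the actions (2) along $w$. If flight $\mu$ starts at $u_\mu$ and ends at $v_\mu$, then
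$$\partial_\mu\Phi=\omega_\mu^\perp\cdot(v_\mu-u_\mu).$$
The map sending $\theta$ to the directions of the vectors $v_\mu-u_\mu$ takes $\prod J_e$ into $\prod I_e$. By Brouwer's theorem it has a fixed point $\theta^*$. This is a periodic orbit, of length $L_w=\Phi(\theta^*)$. Differentiating (2) twice shows that the Hessian there is $-Q$, where
$$Q(x)=\sum_\mu\big[d_\mu x_\mu^2+r_\mu(x_\mu+x_{\mu-1})^2\big],\qquad c|x|^2\le Q(x)\le C|x|^2. \tag{3}$$
Here $d_\mu$ is the flight length, $r=\frac a2\sin(\psi/2)$ at a reflection, and $r=0$ at a creeping bounce.

We also need a global form of (3), which comes from a version of the familiar monotone form of dispersing billiards [11]. Let a tilde denote the value at $\theta$ minus the value at $\theta^*$, and put $q_\mu=\tilde\omega_\mu\cdot\tilde u_\mu$. Then $q_{\mu+1}\ge\tilde\omega_\mu\cdot\tilde v_\mu$. At a reflection this follows from convexity, because $\omega_{\mu+1}-\omega_\mu$ is an outward normal. At a creeping bounce both sides vanish.

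Since $|J_e|<\pi$, we have $v_\mu-u_\mu=|v_\mu-u_\mu|\,\omega_\mu+O(|\partial_\mu\Phi|)$. The identity $(\omega-\omega^*)\cdot(d\,\omega-d^*\omega^*)=\frac12(d+d^*)|\tilde\omega|^2$ now gives
$$q_{\mu+1}-q_\mu\ge c|\tilde\theta_\mu|^2-C|\partial_\mu\Phi|^2. \tag{4}$$
Summing around the word, we obtain in Euclidean norms
$$|\nabla\Phi(\theta)|\ge c|\theta-\theta^*|. \tag{5}$$

Next we attach amplitudes to the bounces. The exact amplitude of one disk is
$$f(\psi)=\frac1{2\pi}\sum_{m\in\mathbb Z}(S(m)-1)e^{-im\psi},\qquad S(\nu)=-\frac{H^{(2)}_\nu(ka)}{H^{(1)}_\nu(ka)}.$$
We use three standard consequences of the Debye and Airy-type expansions [12] and of the symmetry $S(-\nu)=e^{-2\pi i\nu}S(\nu)$.

(a) For integer $m$, $|H_m^{(1)\prime}(ka)/H_m^{(1)}(ka)|\le C(1+|m|/K)$. Also $S(m)-1=O(e^{-c|m|})$ for $|m|\ge3aK/2$.

(b) Let $K^{1/3}\le y_0=o(K)$. In the rectangle $|\mathrm{Re}\,\nu|\le4aK$, $|\mathrm{Im}\,\nu|\le y_0$, the poles of $S$ are simple and lie at points $\pm\nu_\ell$, where
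$$\nu_\ell-ka=e^{i\pi/3}(ka/2)^{1/3}|a_\ell|\,(1+o(1))$$
and $a_\ell$ is the $\ell$-th zero of $\mathrm{Ai}$. The residues at $\nu_\ell$ are $O(K)$, and consecutive values of $\mathrm{Im}\,\nu_\ell$ differ by more than $2$. At distance at least $1$ from the poles,
$$|S(x+iy)|\le\exp\big(-2y\,\Theta(x/aK)+o(y_0)\big).$$
Here $\Theta$ is $\arccos$, extended by constants outside $[-1,1]$.

(c) For $\nu/ka$ in a complex neighbourhood of a compact subset of $(-1,1)$, $S$ equals
$$-i\exp\big[-2i\big(\sqrt{k^2a^2-\nu^2}-\nu\arccos(\nu/ka)\big)\big]$$
times an analytic symbol with leading term $1$.

An *analytic symbol* has an expansion $\sum b_mk^{-m}$ with holomorphic coefficients $|b_m|\le C^{m+1}m^m$, and a remainder $O((Cm/K)^m)+O(e^{-cK})$ after $m\le cK$ terms. This class is preserved by division by a symbol with nonvanishing leading term, and by integration through a nondegenerate saddle with holomorphic parameters [13]. Applied to Sommerfeld's integrals, these two properties give (c) in the form stated.

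We claim that
$$f(\psi)=-\sqrt{\frac{ikr}{2\pi}}\,e^{-2ika\sin(\psi/2)}\sum_{m=0}^M\frac{b_m(\psi)}{k^m}+\sum_\pm e^{ika\psi^\pm}b^\pm(\psi)+O(e^{-cM}), \tag{6}$$
where the $b_m$ are the coefficients of an analytic symbol, $b_0=1$, and
$$b^\pm(\psi)=\sum_{\ell=1}^M\frac{i\,\mathrm{Res}_{\nu_\ell}S}{1-e^{2\pi i\nu_\ell}}\;e^{i(\nu_\ell-ka)\psi^\pm}. \tag{7}$$
This is Watson's transformation [14], with a remainder estimate.

To prove it, let $\Psi$ be the indicator of $[-2aK,2aK]$ convolved with a Gaussian of variance $K$, and put $F=\Psi Se^{-i\nu\psi}$. Poisson summation gives $\sum\Psi(m)e^{-im\psi}=O(e^{-cK})$. By (a), $2\pi f=\sum F(m)+O(e^{-cK})$, and hence
$$2\pi f=\int F\,d\nu+\int_{+}\frac{F\,d\nu}{e^{-2\pi i\nu}-1}+\int_{-}\frac{F\,d\nu}{e^{2\pi i\nu}-1}+O(e^{-cK}).$$
The contours run on, just above and just below the real axis, between $\pm(\lfloor3aK\rfloor+\frac12)$. Near their ends $\Psi=O(e^{-cK})$.

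Choose $y_0$ midway between $\mathrm{Im}\,\nu_M$ and $\mathrm{Im}\,\nu_{M+1}$, so that $M\le y_0=o(K)$. Move the last two contours to $\mathrm{Im}\,\nu=\pm y_0$. The residues give (7), and by (b) the remaining integrals are $O(e^{-cy_0})$.

The first integral has a saddle at $\nu=ka\cos(\psi/2)$. Move its contour to height $y_0$ on the left of the saddle and to $-y_0$ on the right. Join the two parts through the saddle by a descent path of length $cK$ inside the region (c). No pole is crossed. Away from the saddle the integrand is $O(e^{-cy_0})$, and the saddle gives the first term of (6). This proves the claim.

Since $\arg(\nu_\ell-ka)\to\pi/3$, the functions $b^\pm$ are holomorphic and $O(e^{-cK^{1/3}})$ in a *fixed* complex neighbourhood of the range of $\psi$. Creeping bounces can therefore be treated by the same saddle point method as reflections.

We can now quantize a primitive orbit $p$ consisting of $n_p$ reflections. Take the closed integral over $\theta_0,\dots,\theta_{n_p-1}$ of $e^{ik\Phi}$ times the reflection amplitudes of (6). Substitute $\theta=\theta^*+gx$, with $g=(ik)^{-1/2}$, and expand formally in $g$.

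Extend $Q$ periodically to $\ell^2(\mathbb Z)$. It is tridiagonal, so the Gaussian measure with covariance $Q^{-1}$ is a Markov chain. Rescale $x_\mu$ to a variable $y_\mu$ of variance $1/2$, and let $\sigma_\mu$ be the correlation coefficient of $y_\mu$ and $y_{\mu+1}$. Then
$$\tfrac12Q=\sum_\mu Q_\mu(y_{\mu+1},y_\mu),\qquad Q_\mu(y,y')=\frac{(1+\sigma_\mu^2)(y^2+y'^2)-4\sigma_\mu yy'}{2(1-\sigma_\mu^2)}.$$
From (3) and $r_\mu\ge c$ we get $c\le-\sigma_\mu\le1-c$. The covariance of $x_\mu$ and $x_0$, for $\mu>0$, is the decaying solution of the linearized equations of motion. Thus $\prod\sigma_\mu=1/\Lambda_p$, where $\Lambda_p$ is the expanding eigenvalue of $p$.

Apart from the factor $(-1)^{n_p}e^{ikL_p}$, the integral is the trace of $T_{n_p-1}\cdots T_0$. The operator $T_\mu$ has kernel $T^0_\mu e^{R_\mu}$, where
$$T_\mu^0=\sqrt{\frac{|\sigma_\mu|}{\pi(1-\sigma_\mu^2)}}\,e^{-Q_\mu},\qquad R_\mu=\sum_{l+l'+2m\ge3}R_{ll'm}\,y^ly'^{l'}g^{l+l'+2m-2},\qquad |R_{ll'm}|\le C^{l+l'+m}m^m. \tag{8}$$
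The terms with $m=0$ come from the action, and the others from the logarithm of the amplitude. Put $A=(y-\partial_y)/\sqrt2$ and $B=(y+\partial_y)/\sqrt2$. Mehler's formula says that $T^0_\mu=|\sigma_\mu|^{1/2}\sigma_\mu^{AB}$. So the harmonic approximation produces the Gutzwiller–Voros weights $|\Lambda_p|^{-1/2}\Lambda_p^{-j}$.

The anharmonic terms are removed by the quantum Birkhoff normal form [15]. We use the Hermite basis and call the entries $(j,j-q)$ of a matrix its *band* $q$. Each $T_\mu$, and also their product, has the form $T^0(1+\sum_{m\ge1} g^mV_m)$, where $V_m$ is a polynomial in $A,B$ of degree at most $3m$.

The product can be diagonalized order by order by a series $U_0=1+O(g)$ with coefficients of the same type. At each order one only divides band $q\ne0$ by $1-\Lambda_p^q$. Transporting $U_0$ around the orbit gives a periodic sequence $U_\mu$ with
$$T_\mu U_\mu=U_{\mu+1}E_\mu,\qquad E_\mu=T^0_\mu+O(g)\ \text{ diagonal}. \tag{9}$$
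Odd powers of $g$ drop out of the eigenvalues, by the symmetry $(y,g)\to(-y,-g)$. The local eigenvalues are therefore
$$t_{p,j}=\frac{(-1)^{n_p}}{|\Lambda_p|^{1/2}\Lambda_p^{j}}\exp\Big(ikL_p+\sum_{m\ge1}\frac{P_{p,m}(j)}{k^m}\Big), \tag{10}$$
where the $P_{p,m}$ are polynomials. The BS condition of the orbit is $t_{p,j}=1$.

At each order in $g$, traces in the Hermite basis converge geometrically and are unchanged by the conjugation. Hence, order by order,
$$\text{the saddle point series of the $s$-th repetition of $p$}\;=\;\sum_{j\ge0}t_{p,j}^{\,s}. \tag{11}$$

**Our first result** is the following bound. *For all primitive reflected orbits $p$, all $j\ge0$ and all $m\ge1$,*
$$|P_{p,m}(j)|\le n_p\,\big(C(j+m)\big)^{m+1}. \tag{12}$$

In particular $\deg P_{p,m}\le m+1$. The terms of top degree form the classical Birkhoff normal form [15], which corresponds to the canonically invariant part considered in [3].

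Let $t^{(M)}_{p,j}$ be (10) with the sum stopped at $m=M$. For a word $w$ with at least one creeping bounce, let $t_w$ be the saddle point series at $\theta^*$ of the integral of $e^{ik\Phi}$ times the amplitudes of (6). In this series the functions $b^\pm$ are held fixed, and terms are kept through relative order $k^{-M}$. We define
$$\Delta_K(k)=\Bigg[\prod_{n_p\le N}\prod_{j=0}^M\Big(1-z^{n_p}t^{(M)}_{p,j}\Big)\;\exp\Big(-\sum_{\substack{w\ \mathrm{creeping}\\|w|\le N}}\frac{z^{|w|}}{|w|}\,t_w\Big)\Bigg]_N. \tag{13}$$
The bracket denotes the cycle expansion, that is, the Taylor polynomial of degree $N$ in $z$, evaluated at $z=1$. This is a finite expression, holomorphic in (1). It involves only real periodic rays and the one-disk data $b_m$, $\nu_\ell$ and $\mathrm{Res}_{\nu_\ell}S$.

The exact counterpart of (13) is $D(z,k)=\det(1-z\mathcal A)$. The operator $\mathcal A$ acts on $L^2$ of the boundary. It extends the data on each disk as an outgoing wave, restricts this wave to the other disks, and changes the sign. Where the single disks have no resonances, the resonances of the system are the zeros of $D(1,k)$, with multiplicity ([8, Sec. 6]; see also [6,7]). By (a), this applies in (1).

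**Our main result** is as follows. *For every system of disks without eclipse and all sufficiently large $K$,*
$$|D(1,k)-\Delta_K(k)|\le\exp(-K^\alpha) \tag{14}$$
*throughout (1). All resonances and all zeros of $\Delta_K$ in $|k-K|\le K^\eta$ are covered by disjoint sets of diameter at most $\exp(-K^\gamma)$. Each of these sets contains equally many resonances and zeros, counted with multiplicity.*

Taking $K=\mathrm{Re}\,k$ reaches every high-energy resonance with $\mathrm{Im}\,k\ge-(\mathrm{Re}\,k)^\eta$. Taking $\alpha$ close to $1$ allows any $\gamma<1-\delta$. We prove (12) first. We then compare the terms of order at most $N$ in the two determinants, bound the higher terms of $D$, and finally compare the zeros.

To prove (12), we carry the idea of Moser's convergence proof for the classical hyperbolic normal form [16] over to Heisenberg's equations of motion. Fix an integer $\Omega\ge1$. For $Z=A$, $B$ or $Y=(A+B)/\sqrt2$, write
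$$Z_\mu=U_\mu^{-1}ZU_\mu,\qquad \hat Z_\mu=E_\mu^{-1}Z_{\mu+1}E_\mu .$$
Rescale the columns of each $U_\mu$ by invertible series in $g$, so that $A_\mu(j+1,j)=\sqrt\Omega$ exactly. This changes neither the eigenvalues nor the values of $E_\mu$ at $g=0$.

The coefficient of $g^m$ in $Z_\mu$ or $\hat Z_\mu$ has only bands $|q|\le3m+1$. At $g=0$, $A_\mu$ has only band $1$ and $B_\mu$ has only band $-1$.

Differentiating the kernel (8) shows that $AT-\sigma^{-1}TA$ and $BT-\sigma TB$ have the kernels
$$-\tfrac1{\sqrt2}(\partial_yR+\sigma^{-1}\partial_{y'}R)\,T,\qquad \tfrac1{\sqrt2}(\partial_yR+\sigma\,\partial_{y'}R)\,T .$$
The kernel $y^ly'^{l'}T$ represents the operator $Y^lTY^{l'}$. Therefore
$$\hat A_\mu=\sigma_\mu^{-1}A_\mu+F_\mu,\qquad \hat B_\mu=\sigma_\mu B_\mu+G_\mu. \tag{15}$$
Here $F_\mu$ and $G_\mu$ are sums of terms $g^{l+l'+2m-1}\hat Y_\mu^lY_\mu^{l'}$ with $l+l'+2m\ge2$, whose coefficients are bounded as in (8).

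For a series $Z=\sum g^mZ_{[m]}$ and $t\ge0$, define the seminorm
$$\|Z\|=\sum_{0\le m\le\Omega/4}t^m\sum_q\ \max_{0\le j\le\Omega-4m}|Z_{[m]}(j,j-q)|.$$
If every $Z_{[m]}$ has only bands $|q|\le4m$, then $\|ZZ'\|\le\|Z\|\,\|Z'\|$. Indeed, in a product $Z_{[m]}(j,j')Z'_{[m']}(j',j'')$ with $j\le\Omega-4(m+m')$ we have $j'\le\Omega-4m'$. This rule applies to diagonal matrices, to $gY_\mu$ and to $g\hat Y_\mu$.

Set
$$\Xi=\max_\mu\big(\|A_\mu\|+\|B_\mu\|+\|\hat A_\mu\|+\|\hat B_\mu\|\big),\qquad \Pi=\max_\mu\big(\|F_\mu\|+\|G_\mu\|\big).$$
Note that $\Xi\ge\sqrt\Omega$. Only terms with $m\le\Omega$ contribute to $\Pi$. So, when $t\Xi$ is below a small constant,
$$\Pi\le t^{-1}\sum_{l+l'+2m\ge2,\ m\le\Omega}(Ct\Xi)^{l+l'}(Cmt^2)^m\le Ct\,\Xi^2. \tag{16}$$

Suppose for the moment that $\Pi\le c_0\sqrt\Omega$, with $c_0$ small. Let $\rho_\mu$ be the diagonal matrix with entries $E_\mu(j)/E_\mu(j-1)$ for $j\ge1$, and $\sigma_\mu$ for $j=0$. Band $1$ of the first equation in (15) reads
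$$\rho_\mu(j)^{-1}=\sigma_\mu^{-1}+F_\mu(j,j-1)/\sqrt\Omega.$$
Hence $\|\rho_\mu\|\le|\sigma_\mu|/(1-c_0)\le|\sigma_\mu|^{2/3}$.

Denote band $q$ by a superscript $(q)$. For $q\ge0$, an entry of $Z^{(q)}_{\mu+1}$ is the corresponding entry of $\hat Z^{(q)}_\mu$ times $q$ entries of $\rho_\mu$, with indices not exceeding the row index. For $q<0$, an entry of $\hat Z^{(q)}_\mu$ is that of $Z^{(q)}_{\mu+1}$ times $|q|$ entries of $\rho_\mu$, with indices not exceeding the column index. In the second case the index count of the product rule applies whenever the band vanishes at $g=0$, since $3m+1\le4m$ for $m\ge1$. Thus (15) gives
$$\begin{aligned}
\|A^{(q)}_{\mu+1}\|&\le|\sigma_\mu|^{2q/3}\big(|\sigma_\mu|^{-1}\|A^{(q)}_\mu\|+\|F^{(q)}_\mu\|\big),&&q\ge2,\\
\|B^{(q)}_{\mu+1}\|&\le|\sigma_\mu|^{2q/3}\big(|\sigma_\mu|\,\|B^{(q)}_\mu\|+\|G^{(q)}_\mu\|\big),&&q\ge0,\\
\|A^{(q)}_{\mu}\|&\le|\sigma_\mu|\big(\|A^{(q)}_{\mu+1}\|+\|F^{(q)}_\mu\|\big),&&q\le0,\\
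\|B^{(q)}_{\mu}\|&\le|\sigma_\mu|^{1/3}\|B^{(q)}_{\mu+1}\|+|\sigma_\mu|^{-1}\|G^{(q)}_\mu\|,&&q\le-2.
\end{aligned}$$
Each line is a uniform contraction, forwards or backwards along the orbit. Sum over $q$ and take the maximum over $\mu$. The bands listed then have total seminorm at most $C\Pi$. Using the first two lines once more, the same bound holds with an extra weight $q$ on the positive bands.

Only band $-1$ of $B_\mu$ remains. It is fixed by the Thomas–Kuhn sum rule, which is the matrix form of the BS rule. Summing the first $j+1$ diagonal entries of $[B_\mu,A_\mu]=1$ gives
$$\sum_{l\le j<l'}\big[B_\mu(l,l')A_\mu(l',l)-A_\mu(l,l')B_\mu(l',l)\big]=j+1. \tag{17}$$
One term is $\sqrt\Omega\,B_\mu(j,j+1)$. Every other term pairs two bands already estimated, and at most $q$ pairs $(l,l')$ have $l'-l=q$. Therefore
$$\sqrt\Omega\,\|B_\mu^{(-1)}\|\le\Omega+1+C\Pi^2 .$$
Together with (15), this shows that $\Pi\le c_0\sqrt\Omega$ implies $\Xi\le C_1\sqrt\Omega$.

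Conversely, if $\Xi\le2C_1\sqrt\Omega$ and $t\le c_1/\sqrt\Omega$ with $c_1$ small, then (16) gives $\Pi\le c_0\sqrt\Omega$. At $t=0$ we have $\Pi=0$, and $\Xi$ is continuous in $t$. Hence $\Xi\le C_1\sqrt\Omega$ all the way to $t=c_1/\sqrt\Omega$.

Finally, apply $g\partial_g$ to (9), take diagonal entries, and sum over $\mu$. The derivatives of the $U_\mu$ cancel around the orbit, and we find
$$g^2\partial_g\log\prod_\mu E_\mu(j)=\sum_\mu\sum_{l,l',m}(l+l'+2m-2)\,R_{ll'm}\,g^{l+l'+2m-1}\big(\hat Y^l_\mu Y^{l'}_\mu\big)(j,j).$$
At $t=c_1/\sqrt\Omega$ the right side has seminorm at most $Cn_p/t$, by the estimate used in (16). Reading off the coefficient of $g^{2m+1}$, with $\Omega=j+8m+4$, proves (12).

We now turn to the exact operator. Green's formula expresses each block of $\mathcal A$ through the Dirichlet-to-Neumann map of one disk and the function $\frac i4H_0^{(1)}(k|x-x'|)$, with $x$ and $x'$ on different disks. By (a), $\mathcal A$ maps $L^2$ to $H^3$ with norm at most $X$. Weyl's inequality then gives, for its eigenvalues,
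$$\sum_l|\lambda_l|^{1/2}\le X. \tag{18}$$
At $k_0=K+iK^\eta$ the same norm is $O(K^Ce^{-cK^\eta})$, so $|D(1,k_0)|\ge1/2$.

Let $\chi_e$ be the indicator of an arc strictly between $I_e$ and $J_e$, convolved with a Gaussian of variance $1/K$. It is entire, and
$$|\chi_e(\theta+iy)|\le e^{Ky^2/2}\chi_e(\theta),\qquad|1-\chi_e(\theta+iy)|\le e^{Ky^2/2}\big(1-\chi_e(\theta)\big). \tag{19}$$
For $x'$ and $x$ near the first and second disks of $e$,
$$H_0^{(1)}(k|x-x'|)=\frac1\pi\int_{J_e}\chi_e(\theta)\,e^{ik\omega\cdot(x-x')}d\theta+O(e^{-cK}),$$
and the same holds for any fixed number of derivatives. To see this, shift $\theta$ to $\theta-i\tau\sin(\theta-\arg(x-x'))$, with $\tau$ small. By (19), only a neighbourhood of the saddle contributes. There $\chi_e=1+O(e^{-cK})$, and the path can be completed to Sommerfeld's contour.

Inserting this formula gives $\mathcal A=\mathcal E\mathcal F+O(e^{-cK})$ in trace norm. The operator $\mathcal E$ superposes plane waves with the weights $\chi_e$. By the Wronskian identity, $\mathcal F$ sends the boundary harmonic $e^{im\vartheta}$ to
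$$-\frac{i^{-m}e^{im\theta}e^{-ik\omega\cdot x_0}}{\pi H^{(1)}_m(ka)} .$$
The operator $\mathcal T=\mathcal F\mathcal E$ acts on $\bigoplus L^2(J_e)$. Its kernel between consecutive flights is therefore
$$\mathcal T(\theta,\theta')=e^{ik(\omega'-\omega)\cdot x_0}f(\psi)\,\chi_{e'}(\theta').$$
By (6), for $n\le N$ and up to a negligible error,
$$\mathrm{tr}\,\mathcal A^n=\sum_{|w|=n}\int_{\prod J_e}e^{ik\Phi}\,\prod\chi_e\ \prod(\text{amplitudes})\ d\theta. \tag{20}$$

These integrals must be evaluated uniformly in their dimension $n$. Deform $\theta$ to $\theta+i\tau\nabla\Phi(\theta)$, for $0\le\tau\le\tau_0$ with $\tau_0$ small. Only neighbouring variables are coupled in $\Phi$, so its Hessian has bounded operator norm. Hence the Jacobians are at most $C^n$, and $\mathrm{Im}\,\Phi\ge(\tau-C\tau^2)|\nabla\Phi|^2$.

By (19), the faces of the box contribute $X^ne^{-cK}$ in Stokes' formula. On the final contour the integrand is at most
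$$X^n\exp\big(-cK|\nabla\Phi(\theta)|^2\big). \tag{21}$$
By (5), we may restrict $x=\theta-\theta^*$ to a Euclidean ball of small fixed radius, and replace the cutoffs there by $1$.

Next move the contour linearly to $\theta^*+(1-i)x$. By (3), $\mathrm{Im}\,\Phi\ge c|x|^2$ during this move, so the boundary of the ball contributes only $X^ne^{-cK}$. Along each ray from the origin, with direction $u\in S^{n-1}$, use the variable $s$ defined by $s^2=-i(\Phi-L_w)$. This change of variable is biholomorphic on a disk of fixed radius. The integral becomes
$$k^{n_0/2}e^{ikL_w}\int_{S^{n-1}}du\int_0^{s_0}e^{-ks^2}s^{n-1}W(s,u,1/k)\,ds+O(X^ne^{-cK}),$$
where $n_0$ is the number of reflections and $s_0$ is a small constant. The function $W(s,u,h)$ is holomorphic and bounded by $C^n$ for $|s|\le2s_0$ and $|h|\le c/M$.

Expand $W$ in $h$, and in $s$ through degree $2M+1$. Odd powers of $s$ cancel under $u\to-u$. For $l\le2M+1$, Cauchy's estimate and the Gaussian moments bound the contribution of the term $s^lh^m$ by $X^n(CM/K)^{m+l/2}$. The Taylor remainder in $s$, and the error from extending the integrals to infinity, are at most $X^n(CM/K)^{M+1}$.

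So each integral in (20) equals its saddle point series through order $k^{-M}$, up to a negligible error. For a creeping word this series is $t_w$.

For the $s$-th repetition of a reflected orbit, with $n=sn_p$, the series is given by (11). We must compare it with $\sum_{j\le M}(t_{p,j}^{(M)})^s$. For $|h|\le c_2/(j+M)$ with $c_2$ small, (12) gives
$$\Big|\sum_{m=1}^MP_{p,m}(j)h^m\Big|\le Cc_2\,n_p(j+1).$$
Regard $(t^{(M)}_{p,j})^s$ as a function of $h=1/k$, with $e^{ikL_p}$ held fixed. Since $|\Lambda_p|\ge e^{cn_p}$, it is at most $X^ne^{-cj}$ on this disk.

For $j\le M$, it therefore differs from its Taylor polynomial of degree $M$ by at most $X^n(CM/K)^M$. For $j>M$, that polynomial is itself at most $X^ne^{-cj}(1+Cj/K)^M\le X^ne^{-cj/2}$. Both errors are negligible after summing over $j$.

Write the expression inside the bracket of (13) as $\exp(-\sum z^n\tau_n/n)$. We have shown that $\tau_n-\mathrm{tr}\,\mathcal A^n$ is negligible for all $n\le N$. Both quantities are at most $X^n$. Truncate the two exponents at order $N$ and apply Cauchy's estimate on $|z|=1/(4X)$. It follows that
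$$\Delta_K(k)-[D(z,k)]_N\quad\text{is negligible}. \tag{22}$$

To bound the higher terms of $D$, we show that $\mathcal A$ has few eigenvalues of appreciable size. This is the mechanism behind the fractal Weyl bound of [8], and we give a direct argument for the form needed here.

Let $\mathcal G$ be the part of $\mathcal T$ that comes from the first term of (6). Take $n=\lceil C_2\log K\rceil$, with $C_2$ large. Then
$$\mathcal A^{2n+2}=\mathcal E\,\mathcal G^{2n+1}\mathcal F+O\big(\exp(-K^{2\varepsilon})\big).$$
The kernel of $\mathcal G^{2n+1}$ is a sum over open chains of flights, with directions $\theta_{-n},\dots,\theta_{n+1}$. The two end directions are fixed and the others are integrated.

Every chain is part of the itinerary of a reflected periodic orbit $\theta^*$, since it can be closed by retracing it. Inequality (4) holds at the interior flights, and $|q_\mu|\le C(|\tilde\theta_\mu|^2+|\tilde\theta_{\mu-1}|^2)$. Multiply (4) by $e^{-c_3|\mu|}$, with $c_3$ small, and sum by parts. The terms containing $q_\mu$ are absorbed, except at the ends, and we obtain
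$$|\tilde\theta_0|+|\tilde\theta_1|\le C|\nabla\Phi|+K^{-1}. \tag{23}$$

Let $\Gamma$ be the set of pairs of consecutive directions of trapped rays, and put $\varrho=K^{-1/2+\varepsilon}$. Now let $\Psi$ be the indicator of the $\varrho$-neighbourhood of $\Gamma$, convolved with a Gaussian of variance $1/K$ in each variable. It satisfies the analogue of (19). Split the middle kernel $\mathcal G(\theta_1,\theta_0)$ into $(1-\Psi)\mathcal G$ and $\Psi\mathcal G$.

For the first part, deform the interior variables as before. This gives (21), with the extra factor $1-\Psi(\theta_1,\theta_0)$. Within distance $\varrho/2$ of $\Gamma$, this factor is at most $e^{-cK\varrho^2}$. Elsewhere (23) gives $|\nabla\Phi|\ge c\varrho$. So the first part contributes $O(\exp(-cK^{2\varepsilon}))$.

Up to an error of the same size, the second part is supported in the $2\varrho$-neighbourhood of $\Gamma$. Since $\Gamma$ is a Lipschitz image of the trapped set, this neighbourhood is covered by $O(K^{\delta+\varepsilon})$ grid squares of side $\varrho$.

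On each square, factor out the linear part of the phase, which does not affect the rank. What remains is holomorphic and at most $\exp(CK^{2\varepsilon})$ on a complex bidisk of radius $4\varrho$. Its Taylor polynomial in $\theta_1$ of degree $C'K^{2\varepsilon}$ approximates it within $\exp(-K^{2\varepsilon})$. Hence $\mathcal A^{2n+2}$ is within $\exp(-cK^{2\varepsilon})$, in norm, of an operator of rank at most $\mathsf r=\lceil CK^{\delta+3\varepsilon}\rceil$.

Order the eigenvalues of $\mathcal A$ by decreasing modulus. Weyl's product inequality for $\mathcal A^{2n+2}$ gives
$$|\lambda_{2\mathsf r}|^{2\mathsf r(2n+2)}\le X^{\mathsf r(2n+2)}\exp(-c\,\mathsf rK^{2\varepsilon}),$$
so that $|\lambda_{2\mathsf r}|\le\exp(-K^\varepsilon)$. With (18) this yields $\sum_{l\ge2\mathsf r}|\lambda_l|\le1$. Consequently
$$\log|D(z,k)|\le K^{\delta+4\varepsilon}\qquad\text{for }|z|\le e^2. \tag{24}$$
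By Cauchy's estimate, the Taylor coefficients of $D$ beyond order $N$ sum to $O(\exp(K^{\delta+4\varepsilon}-2N))$. Together with (22), this proves (14).

It remains to compare the zeros. By (24), the bound $|D(1,k_0)|\ge1/2$ and Jensen's formula, $D(1,\cdot)$ has $O(K^{\delta+4\varepsilon})$ zeros in $|k-k_0|\le8K^\eta$. Surround each by a disk of radius $\exp(-2K^\gamma)$. Divide out the Blaschke product of these zeros and apply Harnack's inequality. Outside the small disks, and for $|k-K|\le3K^\eta$, we get
$$\log|D(1,k)|\ge-CK^{\delta+4\varepsilon+\gamma}>-K^\alpha .$$
By (14), $|D-\Delta_K|<|D|$ there, so $\Delta_K$ has no zero outside the small disks. By Rouché's theorem, each connected component of their union that meets $|k-K|\le K^\eta$ contains equally many zeros of both functions. Each component has diameter at most $CK\exp(-2K^\gamma)\le\exp(-K^\gamma)$. This completes the proof.

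For three equal disks of radius $a$ with centres at mutual distance $R$, the result covers every $R>4a/\sqrt3$. This includes the value $R=6a$ used in [3] and extends to the onset of eclipse. If the $P_{p,m}$ and the creeping words are omitted, (13) reduces to a truncated cycle expansion of the Gutzwiller–Voros determinant. With them, the product over orbits and transverse quantum numbers proposed in [3] locates resonances more accurately than any power of $\hbar$.

The result has limits. It is asymptotic and says nothing about the lowest resonances. It uses a number of $\hbar$ corrections that grows with $k$, so it does not decide whether the uncorrected Gutzwiller–Voros zeros approach the resonances. The number of orbits in (13) is exponential in $K^\alpha$, so the formula is not an efficient algorithm. The proof of (12) uses only the form (8) of the kernels, but the treatment of creeping relies on the circular shape. For general analytic obstacles, an analogue of (6) would be needed.

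---

[1] M. C. Gutzwiller, J. Math. Phys. **12**, 343 (1971); A. Voros, J. Phys. A **21**, 685 (1988).

[2] P. Gaspard and S. A. Rice, J. Chem. Phys. **90**, 2242 and 2255 (1989); P. Cvitanović and B. Eckhardt, Phys. Rev. Lett. **63**, 823 (1989).

[3] G. Vattay, *Bohr-Sommerfeld Quantization of Periodic Orbits*, arXiv preprint (November 1995).

[4] P. Gaspard and D. Alonso, Phys. Rev. A **47**, R3468 (1993); G. Vattay and P. E. Rosenqvist, Phys. Rev. Lett. **76**, 335 (1996).

[5] J. B. Keller, J. Opt. Soc. Am. **52**, 116 (1962); G. Vattay, A. Wirzba and P. E. Rosenqvist, Phys. Rev. Lett. **73**, 2304 (1994); P. E. Rosenqvist, G. Vattay and A. Wirzba, arXiv:chao-dyn/9602010.

[6] A. Wirzba, Phys. Rep. **309**, 1 (1999), arXiv:chao-dyn/9712015.

[7] C. Gérard, Mém. Soc. Math. France **31** (1988); A. Iantchenko, *Scattering poles near the real axis for two strictly convex obstacles*, arXiv:math/0702022.

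[8] S. Nonnenmacher, J. Sjöstrand and M. Zworski, Ann. of Math. **179**, 179 (2014), arXiv:1105.3128.

[9] F. Faure, Ann. Inst. Fourier **57**, 2525 (2007); J. Moy, arXiv:2610.09046.

[10] J. Palis and F. Takens, *Hyperbolicity and Sensitive Chaotic Dynamics at Homoclinic Bifurcations* (Cambridge, 1993), Ch. 4.

[11] N. Chernov and R. Markarian, *Chaotic Billiards* (AMS, 2006).

[12] G. N. Watson, *A Treatise on the Theory of Bessel Functions*, 2nd ed. (Cambridge, 1944), Ch. 8; F. W. J. Olver, Phil. Trans. R. Soc. A **247**, 328 (1954); J. A. Cochran, Numer. Math. **7**, 238 (1965).

[13] J. Sjöstrand, *Singularités analytiques microlocales*, Astérisque **95** (1982), Secs. 1–2.

[14] G. N. Watson, Proc. R. Soc. A **95**, 83 (1918); H. M. Nussenzveig, Ann. Phys. **34**, 23 (1965).

[15] A. Iantchenko and J. Sjöstrand, Amer. J. Math. **124**, 817 (2002); A. Iantchenko, J. Sjöstrand and M. Zworski, Math. Res. Lett. **9**, 337 (2002).

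[16] J. Moser, Comm. Pure Appl. Math. **9**, 673 (1956). For a classical nonstationary version see D. DeLatte, Random Comput. Dynam. **1**, 229 (1992/93).
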